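# The Nash system need not converge to the mean field game

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-horizon stochastic differential game on the circle with smooth data and nondegenerate idiosyncratic noise. Its mean field game system has exactly one solution for each initial distribution, and its $N$-player Nash system has exactly one solution, but the second does not converge to the first. The failure occurs for every initial distribution, along every subsequence, and for an open set of costs. It affects both values and trajectories, and the limiting population is random although there is no common noise. We also show that in potential games closed-loop equilibria need not select the minimizer of the potential, and that open-loop and closed-loop equilibria can have different limits. The proofs rest on estimates for the Nash system that are uniform in $N$ and remain valid across shocks.

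## 1. Introduction

### 1.1 The convergence problem

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\mathcal P$ be the set of probability measures on $\mathbb T$ with the Kantorovich distance $\mathbf d_1$. Write $\langle f,m\rangle=\int f\,dm$. For $\mathbf x\in\mathbb T^N$ put
$$m_{\mathbf x}=\frac1N\sum_j\delta_{x_j},\qquad m^i_{\mathbf x}=\frac1{N-1}\sum_{j\ne i}\delta_{x_j}.$$

Fix a smooth even Hamiltonian $H$ with $H(0)=0$, $H''(0)=1$ and $0<H''\le1$, and let $L$ be its Legendre transform. Examples are $p^2/2$ and the globally Lipschitz function $\sqrt{1+p^2}-1$.

Player $i$ controls $dX^i_t=\alpha^i_t\,dt+\sqrt2\,dW^i_t$ and minimizes
$$\mathbb E\Big[\int_0^T\big(L(\alpha^i_t)+F(X^i_t,m^i_{\mathbf X_t})\big)dt+G(X^i_T,m^i_{\mathbf X_T})\Big].$$
The Brownian motions $W^i$ are independent of each other and of $\mathbf X_0$. The *closed-loop equilibrium* is the feedback $\alpha^i=-H'(\partial_iv^i)$, where $(v^i)$ solves the Nash system
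$$-\partial_tv^i-\sum_j\partial_j^2v^i+H(\partial_iv^i)+\sum_{j\ne i}H'(\partial_jv^j)\,\partial_jv^i=F(x_i,m^i_{\mathbf x}),\qquad v^i(T,\mathbf x)=G(x_i,m^i_{\mathbf x}).\tag{1}$$
An *open-loop equilibrium* is a Nash equilibrium among square-integrable controls that are progressively measurable for the filtration $(\mathcal F_t)$ of $\mathbf X_0$ and the $W^j$. In both cases we write $\mu^N_t=m_{\mathbf X_t}$.

The mean field game (MFG) system of Lasry–Lions [LL] and Huang–Malhamé–Caines [HMC] is
$$\begin{cases}-\partial_tu-u_{zz}+H(u_z)=F(z,m_t),& u(T,z)=G(z,m_T),\\ \partial_tm-m_{zz}-(H'(u_z)m)_z=0,& m|_{t=0}=m_0.\end{cases}\tag{2}$$
The convergence problem asks whether (2) describes the equilibria as $N\to\infty$.

### 1.2 Previous results

Cardaliaguet, Delarue, Lasry and Lions [CDLL] proved convergence when the master equation has a classical solution, in particular for smooth monotone costs. With $U(0,z,m_0)=u(0,z)$, they obtained
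$$\frac1N\sum_i|v^i(0,\mathbf x)-U(0,x_i,m_{\mathbf x})|\le C/N .$$
Later work weakened the regularity [MZ] or used other forms of monotonicity [CJR].

Without monotonicity, limit points are *weak* equilibria, in which the flow of measures may be random [Fi, La1, La2, LLF, Dj]. Lacker [La1] found weak equilibria that are not mixtures of solutions of (2), and showed that they are limits of *approximate* equilibria. Solutions of (2) are also limits of approximate equilibria, so these results do not decide what the exact equilibria do.

Beyond the monotone and short-time regimes, limits of exact equilibria have been identified for two-state models [CDFP, BZ]. In open loop they have been identified for linear-quadratic models [DF, CD] and submodular potential games [DJS]. In these cases the limit is a solution of the MFG system or a mixture of solutions.

For potential games it is conjectured that the limit minimizes the potential; see [CD] and [DJS, Conjecture 1.4]. Those papers treat open-loop equilibria. The closed-loop version holds in the model of [CDFP], and the closed-loop case is raised in [DJS, Remark 1.1].

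The negative results I know of concern other settings: ergodic games with punishment strategies [CR], a stopping game with several mean field equilibria [NST], and singular interactions [CCP].

### 1.3 New results

For a cost $G$, set
$$\|G\|_*=\sup_m\|G(\cdot,m)\|_{C^4},\qquad [G]=\|G\|_*+\sup_{m\ne m'}\frac{\|G(\cdot,m)-G(\cdot,m')\|_{C^4}}{\mathbf d_1(m,m')},$$
where $\|f\|_{C^l}=\max_{j\le l}\sup|f^{(j)}|$. Call $G$ *smooth* if $[G]<\infty$ and $(z,\mathbf x)\mapsto G(z,m_{\mathbf x})$ is $C^\infty$ for every $N$.

Fix a smooth, odd, nondecreasing function $g_0$ with $g_0=1$ on $[1,\infty)$. Put $g(y)=g_0(y/\varepsilon^4)$. The parameter $\varepsilon>0$ is small but **fixed**; it does not depend on $N$.

**Theorem A (failure of the mean field limit).** *Let*
$$\phi(z)=\cos z+\cos2z+\frac\varepsilon8,\qquad \psi(z)=1+2\cos z-\cos2z,\qquad G^0(z,m)=\varepsilon\,g(\langle\phi,m\rangle)\,\psi(z).$$
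*There are $\varepsilon_0,c,C>0$, depending only on $H$ and $g_0$, with the following property. Let $\varepsilon\le\varepsilon_0$ and $T\ge2\log(1/\varepsilon)$. Let $F,G$ be smooth with $[G-G^0]\le\varepsilon^3$ and $[F]\le\varepsilon^3e^{-2T}$; for example, $F=0$ and $G=G^0$.*

*(a) For every $m_0\in\mathcal P$, system (2) has exactly one solution $(u,m)$. It satisfies $|u(0,z)-\varepsilon/2|\le C\varepsilon^2$.*

*(b) For all large $N$, system (1) has exactly one classical solution, and*
$$\frac1N\sum_i\Big|v^i(0,\mathbf x)-\frac{2^{1/3}}3\,\varepsilon\Big|\le C\varepsilon^2\qquad\text{for every }\mathbf x\in\mathbb T^N .$$

*(c) For every $m_0$ and all initial positions, $\mathbb P\big(\mathbf d_1(\mu^N_{T-1},m_{T-1})\ge c\varepsilon\big)\to1$.*

*(d) For all initial positions, $\liminf_N\operatorname{Var}\langle\phi,\mu^N_T\rangle\ge c\varepsilon^2$.*

*(e) If $H=p^2/2$ and $T\le\varepsilon^{-1/2}$, there is exactly one open-loop equilibrium, and it also satisfies (c) and (d).*

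Note that $2^{1/3}/3=0.4199\ldots\ne1/2$. So $U(0,\cdot,\cdot)$ is well defined, yet for small $\varepsilon$ the estimate of [CDLL] fails at every $\mathbf x$. Every limit law of $\mu^N$ is nondegenerate and gives probability zero to the unique solution of (2).

**Theorem B (failure of selection by the potential).** *Let $\phi(z)=\cos z+\cos2z$, $\Gamma(y)=\int_0^yg$ and $\mathcal G(m)=-\varepsilon\Gamma(\langle\phi,m\rangle)$. Take $F=0$, and let*
$$G(z,m)=-\varepsilon\,g(\langle\phi,m\rangle)\big(\phi(z)-\langle\phi,m\rangle\big)$$
*be the linear derivative of $\mathcal G$, normalized as in [CDLL]. There is $T_1>0$ such that, for $0<\varepsilon\le T\le T_1$, the following holds for a nonempty open set of $m_0\in\mathcal P$. Here $\mu^N_0\to m_0$, and all limits are in probability.*

*(a) The potential $\int_0^T\langle L(\alpha_t),m_t\rangle dt+\mathcal G(m_T)$, subject to $\partial_tm=m_{zz}-(\alpha m)_z$, has a unique minimizing flow $m^-$. System (2) also has a solution with flow $m^+\ne m^-$.*

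*(b) The closed-loop equilibria converge to $m^+$.*

*(c) Add $\varepsilon g(\langle\phi,m\rangle)$ to $G$. This term does not depend on $z$, so the flows solving (2) are unchanged. The closed-loop equilibria now converge to $m^-$.*

*(d) If $H=p^2/2$, the open-loop equilibria converge to $m^-$.*

So the closed-loop version of the selection conjecture is false. By (b) and (c), no rule that depends only on $H$, $T$, $F_z$, $G_z$ and $m_0$ can predict the closed-loop limit. Both examples extend to $\mathbb T^d$: use the Hamiltonian $H(|p|)$ and let the costs depend only on first coordinates.

The theorems have the following limits. Uniqueness in A(a) concerns the horizon $T$, and is not claimed for subgames starting near $T$. We do not identify the limit law in Theorem A. The open-loop conjecture of [DJS] is not decided here.

### 1.4 Mechanism and method

The following picture is only motivation. Let $s_t$ be the conditional expectation of $g(\langle\phi,\mu^N_T\rangle)$. Let $\varepsilon y_t$ be the forecast of $\langle\phi,\mu^N_T\rangle$ under zero control. To leading order $\dot y=a(t)s$, and $s$ solves $\partial_ts+a(t)s\,\partial_ys=0$ with a viscosity of order $1/N$.

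In Theorem A, $a>0$ near $T$ and $a<0$ earlier. System (2) sees only $\int_0^Ta<0$, which gives uniqueness. The viscous equation, solved backward, forms a shock while $a>0$, and the shock then opens into a rarefaction fan. This is irreversible, so the two answers differ. Conservation laws appear in [CDFP, DF]. Graber and Mészáros [GM] observed, for a limit equation, that rarefaction waves can correspond to no mean field equilibrium.

The difficulty is that (1) does not reduce to a scalar equation, and inside the shock a single player's influence does not vanish as $N\to\infty$. We compare each player with a *ghost* who observes the population but does not affect it. We then bound the vector of all $N$ differences in the unnormalized $\ell^2$ norm. This quantifies the principle that few players can be influential [AS, La2]. Step 3 of that proof adapts Tevzadze's smallness argument for quadratic backward equations [Te].

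## 2. Preliminaries

The constants $c$, $C$ and those in $O(\cdot)$ depend only on $H$ and $g_0$, never on $\varepsilon$, $T$ or $N$. We always take $\varepsilon$ small and then $N$ large. The threshold for $N$ and the terms $o(1)$ may depend on all the data, but not on $(t,\mathbf x)$.

The norm $|\cdot|$ is the unnormalized Euclidean norm, or the Hilbert–Schmidt norm for matrices. The operators $\nabla$ and $\Delta$ act on $\mathbf x$. Put
$$\tau=T-t,\qquad \omega(t)=e^{-\tau},\qquad \theta(t)=\min(1,\sqrt\tau).$$

The function $H'$ is 1-Lipschitz, and $H'(p)=p+O(|p|^3)$. Also $\|H(f)\|_{C^3}\le C\|f\|_{C^3}^2$ when $\|f\|_{C^3}\le1$. For $l\le3$, the heat semigroup $P_r=e^{r\partial_z^2}$ satisfies
$$\|(P_rf)'\|_{C^l}\le Ce^{-r}\min\big\{\|f'\|_{C^l},\,(1+r^{-1/2})\|f\|_{C^l}\big\}.\tag{3}$$
Since $e^{-(r-t)}\omega(r)^2=\omega(t)\omega(r)$, it follows that
$$\|f_r\|_{C^l}\le A\,\omega(r)^2\ \text{ for all }r\quad\Longrightarrow\quad\Big\|\partial_z\int_t^TP_{r-t}f_r\,dr\Big\|_{C^l}\le CA\,\omega(t)\theta(t).\tag{4}$$

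**Lemma 1.** *Let $f:[t_0,T]\times\mathbb T^N\to\mathbb R^n$ be smooth. Suppose $|(\partial_t+\Delta)f|\le\Lambda|\nabla f|+A$ for constants $\Lambda>0$ and $A\ge0$. Then*
$$\sup|\nabla f|\le4\Lambda\sup|f|+2\sup|\nabla f(T,\cdot)|+A/\Lambda .$$

*Proof.* Let $Z$ be a standard Gaussian vector in $\mathbb R^N$. For bounded $h:\mathbb T^N\to\mathbb R^n$,
$$\partial_je^{r\Delta}h(\mathbf x)=(2r)^{-1/2}\,\mathbb E\big[h(\mathbf x+\sqrt{2r}Z)Z_j\big].$$
Bessel's inequality gives $|\nabla e^{r\Delta}h|\le(2r)^{-1/2}\sup|h|$. Apply Duhamel's formula on $[t,\min(t+r_0,T)]$, where $\sqrt{2r_0}=1/(2\Lambda)$. With $D=\sup|\nabla f|$, we get
$$D\le2\Lambda\sup|f|+\sup|\nabla f(T,\cdot)|+\frac{\Lambda D+A}{2\Lambda}.\qquad\square$$

## 3. Estimates for the Nash system

Set $p_i=\partial_iv^i$, $\alpha_i=-H'(p_i)$ and $\mathcal L=\partial_t+\Delta+\alpha\cdot\nabla$. Let $\mathbb E_{t,\mathbf x}$ refer to the diffusion generated by $\mathcal L$, started from $\mathbf x$ at time $t$. System (1) reads
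$$\mathcal Lv^i=H(p_i)-p_iH'(p_i)-F(x_i,m^i_{\mathbf x}).\tag{5}$$
Define the ghost value $w(t,z,\mathbf x)$ by
$$\mathcal Lw+w_{zz}=H(w_z)-F(z,m_{\mathbf x}),\qquad w(T,z,\mathbf x)=G(z,m_{\mathbf x}).\tag{6}$$
On functions of $(t,z,\mathbf x)$, the operators $\partial_j$, $\nabla$ and $\mathcal L$ act with $z$ frozen. Put
$$\bar w=\mathbb E_{t,\mathbf x}P_\tau G(\cdot,\mu^N_T),\qquad \rho^i=v^i-w(t,x_i,\mathbf x),\qquad q_i=p_i-w_z(t,x_i,\mathbf x),\qquad\gamma=\varepsilon(\theta+\varepsilon).$$

**Proposition 2.** *Let $T>0$, and let $F,G$ be smooth with $\|G\|_*\le20\varepsilon$ and $\|F\|_*\le\varepsilon^3e^{-2T}$. For large $N$, (1) and (6) have unique classical solutions, and*
$$|w|\le C\varepsilon,\qquad\|w_z\|_{C^3}\le C\varepsilon\omega,\qquad|w-\bar w|\le C\varepsilon^2,\qquad|w_z-\bar w_z|\le C\varepsilon^2\omega\theta,\tag{7}$$
$$|\rho|\le C\gamma,\qquad\mathbb E_{t,\mathbf x}\int_t^T|q|^2dr\le C\varepsilon^2,\tag{8}$$
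$$|\alpha|\le|p|\le C\varepsilon\sqrt N,\qquad|\nabla\rho|\le C\gamma\,\varepsilon\sqrt N.\tag{9}$$

The Lipschitz constants of $F$ and $G$ in $m$ need not be small. They affect only the threshold for $N$.

*Proof.* System (1) is semilinear with smooth data. So it has a unique maximal smooth solution backward from $T$, which continues as long as its $C^1$ norm stays bounded. If $p$ is bounded, then (5), the maximum principle and Lemma 1 bound that norm. It therefore suffices to prove the estimates on the interval of existence. Likewise, the solution of (6) continues as long as $w_z$ is bounded.

**Step 1: the ghost.** Itô's formula gives
$$w=\bar w+\mathbb E_{t,\mathbf x}\int_t^TP_{r-t}\big[F(\cdot,\mu^N_r)-H(w_z(r,\cdot,\mathbf X_r))\big]dr.\tag{10}$$
Let $n(t)=\sup_{r\ge t,\,\mathbf x}\|w_z(r,\cdot,\mathbf x)\|_{C^3}/\omega(r)$. By (3) and (4), $n\le C\varepsilon+Cn^2$ as long as $n\le1$. Since $n$ is continuous and $n(T)\le20\varepsilon$, we get $n\le C\varepsilon$. Inserting this in (10) proves (7). By (6), we also have $|\mathcal L\partial_z^lw|\le C\varepsilon\omega$ for $l=0,1,2$.

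**Step 2: influence on the ghost.** Define
$$D_0^2=\sum_j\sup_z|\partial_jw|^2,\qquad D_1^2=\sum_j\sup_z|\partial_jw_z|^2 .$$
For any smooth $f(z,\mathbf x)$, the Sobolev inequality on $\mathbb T$ gives
$$\sum_j\sup_z|\partial_jf|^2\le C\int_{\mathbb T}\big(|\nabla f|^2+|\nabla f_z|^2\big)dz.\tag{11}$$
For smooth $f(t,\mathbf x)$, possibly vector valued, Itô's formula for $|f|^2$ gives
$$2\,\mathbb E\int_{t'}^{t''}|\nabla f|^2dr\le\sup|f(t'',\cdot)|^2+2\,\mathbb E\int_{t'}^{t''}|f|\,|\mathcal Lf|\,dr.\tag{12}$$
Apply (12) to $w$ and $w_z$ on $[t,T]$. Apply it also to $w_z$ and $w_{zz}$ on each interval $[T-j-1,T-j]\cap[t,T]$. Such an interval has length at most $\theta(t)^2$, and it contributes at most $C\varepsilon^2e^{-2j}$ to $\mathbb E\int D_1^2$. Using (11) and Cauchy–Schwarz on each interval, we obtain
$$\mathbb E_{t,\mathbf x}\int_t^TD_0^2\,dr\le C\varepsilon^2,\qquad\mathbb E_{t,\mathbf x}\int_t^TD_1\,dr\le C\varepsilon\theta.\tag{13}$$

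**Step 3: the remainder.** With derivatives of $w$ evaluated at $z=x_i$,
$$\mathcal L\big[w(t,x_i,\mathbf x)\big]=H(w_z)-F(x_i,m_{\mathbf x})-H'(p_i)w_z+2\partial_iw_z .$$
Subtracting this from (5) gives
$$\mathcal L\rho^i=\big[H(p_i)-H(p_i-q_i)-H'(p_i)q_i\big]-2\partial_iw_z+F(x_i,m_{\mathbf x})-F(x_i,m^i_{\mathbf x}).$$
The bracket has modulus at most $q_i^2/2$. Since $q_i=\partial_iw+\partial_i\rho^i$, we have $|q|\le D_0+|\nabla\rho|$. Also $\mathbf d_1(m_{\mathbf x},m^i_{\mathbf x})\le\pi/N$. Hence
$$|\mathcal L\rho|\le|\nabla\rho|^2+D_0^2+2D_1+o(1),\qquad|\rho(T,\cdot)|=o(1).\tag{14}$$
Each entry of $\nabla\rho(T,\cdot)$ is $O([G]/N)$, so $|\nabla\rho(T,\cdot)|\le C[G]$.

Let
$$S(t)=\sup_{r\ge t,\,\mathbf x}|\rho(r,\mathbf x)|,\qquad Q(t)=\sup_{r\ge t,\,\mathbf x}\mathbb E_{r,\mathbf x}\int_r^T|\nabla\rho|^2 .$$
By (13) and (14), $\mathbb E_{r,\mathbf x}\int_r^T|\mathcal L\rho|\le Q(t)+C\gamma(t)$ for $r\ge t$. Itô's formula for $\rho$, and (12), give
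$$S\le Q+C\gamma,\qquad2Q\le S^2+2S(Q+C\gamma).$$
While $S\le1/2$, the second inequality gives $Q\le S^2+C\gamma S$. The first then gives $S\le C\gamma$, and so $Q\le C\gamma^2$. Since $S$ is continuous, $S(T)=o(1)$ and $C\gamma<1/2$, these bounds hold throughout. Together with (13), this proves (8).

**Step 4: pointwise gradients.** Choose $C_1\geq1$ with $|w_z|\le C_1\varepsilon$, and put $\Lambda=2C_1\varepsilon\sqrt N$. Suppose that $|p|\le\Lambda$ and $|\nabla\rho|\le\Lambda$ on $[t,T]\times\mathbb T^N$. Both inequalities are strict at $t=T$.

Apply Lemma 1 to $\partial_z^lw$ for $l\le2$ and fixed $z$. The source terms and terminal gradients are bounded independently of $N$, while $\Lambda\to\infty$. With (11), this gives $D_0+D_1\le C\varepsilon\Lambda$. By (14),
$$|(\partial_t+\Delta)\rho|\le2\Lambda|\nabla\rho|+C\varepsilon^2\Lambda^2 .$$
Lemma 1 now gives
$$|\nabla\rho|\le C\gamma(t)\Lambda+C[G]+C\varepsilon^2\Lambda\le C\gamma(t)\Lambda .$$
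Consequently $|p|\le\Lambda/2+D_0+|\nabla\rho|\le(1/2+C\varepsilon)\Lambda$. Both assumed bounds improve strictly, so by continuity they hold throughout. This proves (9) and global existence. $\square$

## 4. The equilibrium feedback in the examples

All our terminal costs have the form
$$G(z,m)=\varepsilon g(\langle\phi,m\rangle)\psi(z)+\varepsilon h(\langle\phi,m\rangle)+\widetilde G(z,m),\qquad[\widetilde G]\le\varepsilon^3 .$$
In Theorem A, $h=0$. In Theorem B, $h(y)=yg(y)$ and $\psi=-\phi$, except that $\psi=1-\phi$ in part (c). In every case $|h'|\le C$ and Proposition 2 applies. Define
$$\phi_t=P_\tau\phi,\qquad\psi_t=P_\tau\psi,\qquad Y(t,\mathbf x)=\langle\phi_t,m_{\mathbf x}\rangle,\qquad s(t,\mathbf x)=\mathbb E_{t,\mathbf x}\,g(\langle\phi,\mu^N_T\rangle).$$
Primes on $\phi_t$ and $\psi_t$ denote $z$-derivatives, which are $O(\omega)$. We have
$$|s|\le1,\qquad\mathcal Ls=0,\qquad\partial_jY=\frac1N\phi_t'(x_j),\qquad\mathcal LY=\frac1N\sum_j\phi_t'(x_j)\alpha_j.\tag{15}$$

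**The open-loop game.** Let $H=p^2/2$ and $T\le\varepsilon^{-1/2}$. Then $T\|G\|_*+T^2\|F\|_*<1$, so each player's cost is strictly convex in her own control. A profile is therefore an equilibrium exactly when
$$\alpha^i_t=-\mathbb E\Big[G_z(X^i_T,m^i_{\mathbf X_T})+\int_t^TF_z(X^i_r,m^i_{\mathbf X_r})\,dr\,\Big|\,\mathcal F_t\Big]\qquad\text{for all }i.$$
This forward-backward system has Lipschitz drift, smooth bounded driver and terminal data, and constant nondegenerate noise. By [MPY, De] it has a unique solution. The solution is $\alpha=-p(t,\mathbf X_t)$, where $p$ is smooth and
$$\mathcal Lp_i=-F_z(x_i,m^i_{\mathbf x}),\qquad p_i(T,\mathbf x)=G_z(x_i,m^i_{\mathbf x}).$$
Here $\mathcal L$ and $s$ are defined using this feedback. Set $\chi=1$ for the closed-loop equilibrium and $\chi=0$ for the open-loop one.

**Lemma 3.** *In both cases $|\alpha|+|\nabla s|\le C\varepsilon\sqrt N$, and*
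$$p_i=\varepsilon s\,\psi_t'(x_i)+\chi\,\varepsilon\,\psi_t(x_i)\,\partial_is+e_i,\qquad|e|\le C\varepsilon^2(\theta+\varepsilon)\sqrt N.\tag{16}$$

The first term is the mean field response. The second reflects the player's effort to influence the collective outcome.

*Proof.* The bound on $\alpha$ is (9) in closed loop. In open loop, the maximum principle gives $|p_i|\le C\varepsilon$. In both cases Lemma 1 then bounds $\nabla s$.

*Closed loop.* Put $\zeta=w-\varepsilon s\psi_t(z)-\varepsilon h(Y)$. By (15),
$$\mathbb E_{t,\mathbf x}|Y(T,\mathbf X_T)-Y(t,\mathbf x)|\le C\varepsilon+CN^{-1/2}.$$
So (7) gives $|\zeta|\le C\varepsilon^2$ and $|\zeta_z|\le C\varepsilon^2(\theta+\varepsilon)$. The functions $\mathcal L\zeta$ and $\mathcal L\zeta_z$, and the terminal gradients of $\zeta$ and $\zeta_z$, are bounded independently of $N$. Lemma 1 gives $|\nabla\zeta|+|\nabla\zeta_z|\le C\varepsilon^3\sqrt N$. Finally,
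$$e_i=(\zeta_z+\partial_i\zeta)(t,x_i,\mathbf x)+\varepsilon h'(Y)\partial_iY+\partial_i\rho^i .$$
Now (16) follows from (9) and (11).

*Open loop.* We have $|e(T,\cdot)|\le2\varepsilon^3\sqrt N$ and
$$\mathcal Le_i=-F_z(x_i,m^i_{\mathbf x})+\varepsilon\psi_t''(x_i)(sp_i-2\partial_is).$$
Thus $|\mathcal Le|\le C\varepsilon^2\omega\sqrt N$. Since $\int_t^T\omega\le\theta$, Itô's formula gives (16). $\square$

## 5. The location of the shock

Write $\langle f\rangle$ for the uniform average of $f$ over $\mathbb T$. Define
$$a(t)=-\langle\phi_t'\psi_t'\rangle,\qquad\lambda(t)=\langle(\phi_t')^2\rangle,\qquad b(t)=\chi\langle(\phi_t')^2\psi_t\rangle,\qquad\beta=\frac{a(T)b(T)}{3\lambda(T)}.$$
Let $\hat m(n)$ be the Fourier coefficients of $m$, and put $\kappa(m)=\big(\sum_{n=1}^6|\hat m(n)|^2\big)^{1/2}$. The three integrands above have degree at most 6. Averaging them against $m$ instead therefore changes the result by $O(\omega^2\kappa(m))$. By Lemma 3,
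$$\mathcal L\hat m_{\mathbf x}(n)=-n^2\hat m_{\mathbf x}(n)+O(\varepsilon),\qquad1\le n\le6.\tag{17}$$

**Proposition 4.** *There is a constant $C_*$ with the following property. Let $t_0\in[0,T)$ satisfy $\tau_0=T-t_0\le1$, and suppose $a\ge0$ on $[t_0,T]$. Put*
$$\ell(\mathbf x)=C_*\varepsilon\tau_0\big(\kappa(m_{\mathbf x})+\varepsilon\sqrt{\tau_0}+\varepsilon^2\big)+3\varepsilon^4 .$$
*Then, for either sign and uniformly in $\mathbf x$,*
$$\pm\big(Y(t_0,\mathbf x)-\beta\varepsilon^2\tau_0\big)\ge\ell(\mathbf x)\quad\Longrightarrow\quad s(t_0,\mathbf x)=\pm1+o(1).$$

*Proof.* Replacing $(\phi,\psi)$ by $(-\phi,-\psi)$ changes the signs of $Y$, $s$, $b$ and $\beta$. It preserves $a$, $\lambda$ and (16). So it suffices to treat the plus sign.

**The profile.** Put
$$\nu=\frac{\varepsilon b(T)}{3\lambda(T)},\qquad V(\sigma)=(1-\sigma^2)(1+\nu\sigma),\qquad k(t)=\frac{a(t)+\varepsilon^2}{2\lambda(t)}.$$
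On $[t_0,T]$ we have $c\varepsilon^2\le k\le C$ and $|\dot k|\le C$. Let $\Theta$ solve $\Theta'=V(\Theta)$ with $\Theta(0)=0$. It increases from $-1$ to $1$, and $\Theta'$ decays exponentially at both ends.

We use the three relations
$$V'(\sigma)=-2\sigma+\nu(1-3\sigma^2),\qquad\varepsilon b/\lambda=3\nu+O(\varepsilon\tau),\qquad\varepsilon\beta=a(T)\nu .$$
For $|\sigma|\le1$ they give
$$a\sigma+k\lambda V'(\sigma)-\varepsilon kbV(\sigma)+\varepsilon\beta=-a\nu+\varepsilon\beta+O(\varepsilon^2+\varepsilon\tau)=O(\varepsilon^2+\varepsilon\tau).\tag{18}$$

**The barrier.** Let $K,M\ge1$ be constants to be chosen, and assume $M\varepsilon\le1$. The constants below do not depend on $K$ or $M$. Set
$$\eta=K(\varepsilon\sqrt{\tau_0}+\varepsilon^2),\qquad R=\sqrt{\eta^2+\kappa(m_{\mathbf x})^2},$$
$$Z=Y-\beta\varepsilon^2\tau-M\varepsilon\tau R-2\varepsilon^4,\qquad\xi=N\varepsilon kZ .$$
As a function of the six Fourier coefficients, $R$ has gradient bounded by $1$ and Hessian bounded by $C/\eta$. The damping in (17) contributes nonpositively to $\mathcal LR$. Hence
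$$|\partial_jR|\le C/N,\qquad\mathcal LR\le C\varepsilon+C/(N\eta)\le C\varepsilon .$$
It follows that
$$N\partial_jZ=\phi_t'(x_j)+O(M\varepsilon\tau),\qquad N|\nabla Z|^2=\lambda+O(R+M\varepsilon\tau).\tag{19}$$

Fix $\delta\in(0,\varepsilon^2]$. We claim that for large $N$,
$$f:=s-\Theta(\xi)+\delta(1+\tau)>0\qquad\text{on }[t_0,T]\times\mathbb T^N .$$
At $t=T$ there are two cases. If $Y\ge\varepsilon^4$, then $s=1$. Otherwise $\xi\le-cN\varepsilon^7$, so $\Theta(\xi)<-1+\delta$. In both cases $f>0$.

Suppose the claim fails. Take a zero $(t,\mathbf x)$ of $f$ with $t$ maximal. At this point $\nabla f=0$, $\Delta f\ge0$ and $\partial_tf\ge0$. Since $\mathcal Ls=0$,
$$\mathcal L[\Theta(\xi)]\le-\delta.\tag{20}$$

**The contact point.** Write $\sigma=\Theta(\xi)$. At $(t,\mathbf x)$,
$$s=\sigma+O(\varepsilon^2),\qquad\partial_js=\varepsilon kV(\sigma)\big(\phi_t'(x_j)+O(M\varepsilon\tau)\big).$$
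So the sum $p_j^0$ of the first two terms in (16) is $O(\varepsilon)$ for every $j$. Therefore $\alpha_j=-p_j^0+O(\varepsilon^3+|e_j|)$. By (16), $\frac1N\sum_j|e_j|\le C\varepsilon R$. Now (15) gives
$$\varepsilon^{-1}\mathcal LY=a\sigma-\varepsilon kbV(\sigma)+O(R+M\varepsilon\tau).$$
Also $\varepsilon^{-1}\mathcal LZ=\varepsilon^{-1}\mathcal LY+\varepsilon\beta+MR-M\tau\mathcal LR$. Combining these with (18) and (19), we find a constant $C_2\ge1$ such that
$$\Xi:=\varepsilon^{-1}\mathcal LZ+kV'(\sigma)N|\nabla Z|^2\ge MR-C_2R-C_2M\varepsilon\tau .$$
Choose $K=2C_2$ and $M=2C_2+2$. Since $\varepsilon\tau\le R/K$, we get $\Xi\ge R\ge\varepsilon^2$. The chain rule then gives
$$\mathcal L[\Theta(\xi)]=\Theta'(\xi)\Big(N\varepsilon^2k\,\Xi+\frac{\dot k}k\,\xi\Big)\ge\Theta'(\xi)\big(cN\varepsilon^6-C\varepsilon^{-2}|\xi|\big).$$
For large $N$, the right side is nonnegative when $|\xi|\le\sqrt N$. When $|\xi|>\sqrt N$, it is at least $-o(1)$ by the decay of $\Theta'$. This contradicts (20) and proves the claim.

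Take $C_*=MK$. The hypothesis on $Y$ then gives $Z(t_0,\mathbf x)\ge\varepsilon^4$. Hence $s(t_0,\mathbf x)\ge\Theta(cN\varepsilon^7)-2\delta$, and $\delta$ was arbitrary. $\square$

## 6. Proof of Theorem A

Here
$$a(t)=2e^{-8\tau}-e^{-2\tau}.$$
Let $t_1=T-\frac16\log2$. Then $a<0$ before $t_1$ and $a>0$ after $t_1$. Put $B(t)=-\int_t^{t_1}a$. Since $e^{-T}\le\varepsilon^2$,
$$\int_0^Ta=-\frac14+O(\varepsilon^4),\qquad B(0)=\frac38\,2^{-1/3}+O(\varepsilon^4).$$
For the same reason,
$$\phi_0=\frac\varepsilon8+O(\varepsilon^2),\qquad\psi_0=1+O(\varepsilon^2),\qquad\int_0^T\omega^2e^{-t}\,dt\le\varepsilon^2.\tag{21}$$

### 6.1 The MFG system

Existence follows from the usual Schauder fixed point argument [LL]. Let $(u,m)$ be any solution, and put $\bar s=g(\langle\phi,m_T\rangle)$. Step 1 of Proposition 2 applies to $u$, without the expectation. It gives
$$\|u_z\|_{C^3}\le C\varepsilon\omega,\qquad u=\varepsilon\bar s\psi_t+O(\varepsilon^2),\qquad u_z=\varepsilon\bar s\psi_t'+O(\varepsilon^2\omega).$$
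The Fourier coefficients of $m_t$ satisfy the ordinary differential equation corresponding to (17). Hence $\kappa(m_t)\le C(e^{-t}+\varepsilon)$. Moreover,
$$\frac d{dt}\langle\phi_t,m_t\rangle=-\langle\phi_t'H'(u_z),m_t\rangle.\tag{22}$$
Using (21), we obtain
$$\langle\phi_t,m_t\rangle=\varepsilon\Big(\frac18+\bar s\int_0^ta\Big)+O(\varepsilon^2).\tag{23}$$
In particular, $\langle\phi,m_T\rangle=\varepsilon(\frac18-\frac{\bar s}4)+O(\varepsilon^2)$.

If $|\langle\phi,m_T\rangle|\ge\varepsilon^4$, then $\bar s$ is the sign of $\langle\phi,m_T\rangle$, which contradicts the last formula. So $|\langle\phi,m_T\rangle|<\varepsilon^4$, and therefore
$$\bar s=\tfrac12+O(\varepsilon).\tag{24}$$
This gives the value of $u(0,\cdot)$ in (a).

For uniqueness, let $(\tilde u,\tilde m)$ be a second solution with the same $m_0$. Put
$$\sigma=\bar s-g(\langle\phi,\tilde m_T\rangle),\qquad D=\sup_t\mathbf d_1(m_t,\tilde m_t),\qquad n=\sup_t\frac{\|u_z-\tilde u_z\|_\infty}{\omega}.$$
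Subtract the Duhamel formulas and use (3) and (4). This gives
$$|u_z-\tilde u_z-\varepsilon\sigma\psi_t'|\le C\omega(\varepsilon n+\varepsilon^3D).$$
The two drifts have Lipschitz constants at most $C\varepsilon\omega$ and differ by at most $n\omega$. Synchronous coupling gives $D\le Cn$. Hence
$$n+D\le C\varepsilon|\sigma|,\qquad H'(u_z)-H'(\tilde u_z)=\varepsilon\sigma\psi_t'+O(\varepsilon^2|\sigma|\omega).$$
Now subtract the two versions of (22). The function $\phi_t'H'(\tilde u_z)$ has Lipschitz constant at most $C\varepsilon\omega^2$, so
$$\langle\phi,m_T-\tilde m_T\rangle=\varepsilon\sigma\int_0^Ta+O(\varepsilon^2|\sigma|)=-\frac{\varepsilon\sigma}4+O(\varepsilon^2|\sigma|).$$
Since $g$ is nondecreasing, $\sigma\langle\phi,m_T-\tilde m_T\rangle\ge0$. This forces $\sigma=0$. Then $D=0$, and the solutions coincide. This proves (a).

### 6.2 The $N$-player equilibria

The argument below applies to both kinds of equilibrium. Write $Y_t=Y(t,\mathbf X_t)$ and $s_t=s(t,\mathbf X_t)$. The process $s_t$ is a martingale with values in $[-1,1]$. Define
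$$y_t=\frac18+\int_0^ta(r)s_r\,dr,\qquad s_*=\frac{2^{1/3}}3 .$$

Let $\Omega_N$ be the event that the martingale parts of $Y_t$ and of $\hat\mu^N_t(n)$, for $1\le n\le6$, have modulus at most $\varepsilon^2$ on $[0,T]$. Their quadratic variations are $O(T/N)$. So $\mathbb P(\Omega_N)\to1$, uniformly in the initial positions.

On $\Omega_N$, (17) gives $\kappa(\mu^N_t)\le C(e^{-t}+\varepsilon)$. By Lemma 3, the last two terms of (16) have Euclidean norm $O(\varepsilon^2\sqrt N)$. Hence
$$\mathcal LY=\varepsilon as+O\big(\varepsilon\omega^2\kappa(m_{\mathbf x})+\varepsilon^2\omega\big).$$
With (21), this yields
$$\sup_t|Y_t-\varepsilon y_t|\le C\varepsilon^2\qquad\text{on }\Omega_N.\tag{25}$$

Apply Proposition 4 with $t_0=t_1$. On $\Omega_N$ we have $\ell(\mathbf X_{t_1})=O(\varepsilon^2)$. So on this event, $|y_{t_1}|\ge C\varepsilon$ implies $s_{t_1}\operatorname{sign}(y_{t_1})\ge7/8$. Since $y$ is bounded, it follows that
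$$y_{t_1}(s_{t_1}-\sigma)\ge\tfrac18|y_{t_1}|-C\varepsilon-C\mathbf 1_{\Omega_N^c}\qquad\text{for all }|\sigma|\le\tfrac34.\tag{26}$$

We now use the sign of $a$ before $t_1$, as in the standard monotonicity argument for forward-backward equations. For $t<t_1$, put $\sigma_t=y_t/B(t)$. Then
$$y_{t_1}=\int_t^{t_1}a(r)(s_r-\sigma_t)\,dr .$$
The martingale property gives two identities:
$$\mathbb E[y_{t_1}\mid\mathcal F_t]=-B(t)(s_t-\sigma_t),$$
$$\mathbb E[y_{t_1}(s_{t_1}-\sigma_t)\mid\mathcal F_t]=\mathbb E\Big[\int_t^{t_1}a(r)(s_r-\sigma_t)^2dr\,\Big|\,\mathcal F_t\Big]\le0 .$$
Combining them with (26), we obtain
$$B(t)|s_t-\sigma_t|\le\mathbb E\big[|y_{t_1}|\,\big|\,\mathcal F_t\big]\le C\varepsilon+C\,\mathbb P(\Omega_N^c\mid\mathcal F_t)\qquad\text{on }\{|\sigma_t|\le\tfrac34\}.\tag{27}$$

*Proof of (b).* Start from a deterministic point $\mathbf x$. We have $\sigma_0=1/(8B(0))=s_*+O(\varepsilon^4)$. So (27) gives
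$$s(0,\mathbf x)=s_*+O(\varepsilon)\qquad\text{for every }\mathbf x.\tag{28}$$
By (7) and (21), $w(0,z,\mathbf x)=\varepsilon s_*+O(\varepsilon^2)$. By (8), $\frac1N\sum_i|\rho^i|\le C\varepsilon/\sqrt N$. This proves (b).

*Proof of (c).* By Doob's inequality, $\sup_t\mathbb P(\Omega_N^c\mid\mathcal F_t)\le\varepsilon$ with probability tending to one. Work on the intersection of this event with $\Omega_N$.

On $[0,T-1]$ we have $B\ge c$ and $\dot\sigma_t=a(t)(s_t-\sigma_t)/B(t)$. By (27), $|\dot\sigma_t|\le C\varepsilon|a(t)|$ for almost every such $t$ with $|\sigma_t|\le3/4$. Since $\int|a|\le C$, it follows that $\sigma_t=s_*+O(\varepsilon)$ on the whole interval. Then (27) gives $s_t=s_*+O(\varepsilon)$ there as well.

By (23), (24) and (25),
$$\langle\phi_{T-1},\mu^N_{T-1}-m_{T-1}\rangle=\varepsilon\Big(s_*-\frac12\Big)\int_0^{T-1}a+O(\varepsilon^2).$$
The integral is less than $-0.06$, and $\phi_{T-1}$ is 1-Lipschitz. This proves (c).

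*Proof of (d).* By (25) and (28), for large $N$,
$$\mathbb EY_T=\varepsilon\Big(\frac18-\frac{s_*}4\Big)+O(\varepsilon^2)\ge\frac\varepsilon{60}.$$
Also $\mathbb Eg(Y_T)=s_*+O(\varepsilon)\le1/2$. Since $g\ge-1$ everywhere and $g=1$ on $[\varepsilon^4,\infty)$, we get $\mathbb P(Y_T<\varepsilon^4)\ge1/4$. Hence
$$\operatorname{Var}Y_T\ge\tfrac14(\varepsilon/60-\varepsilon^4)^2 .$$

*Proof of (e).* Existence and uniqueness were shown in Section 4. The proofs of (28), (c) and (d) used the equilibrium only through Lemma 3 and Proposition 4, which also hold for $\chi=0$. $\square$

## 7. Proof of Theorem B

Put $\bar Y=\langle P_T\phi,m_0\rangle$. Consider the open set of $m_0$ defined by
$$\kappa(m_0)<\varepsilon^2,\qquad-\tfrac3{16}\varepsilon^2T<\bar Y<-\tfrac1{16}\varepsilon^2T.\tag{29}$$
It contains the measure with density $1-\frac14\varepsilon^2Te^T\cos z$ with respect to the uniform law.

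**Two equilibria.** Let $u^\pm$ solve the Hamilton–Jacobi equation in (2) with terminal value $\mp\varepsilon\phi$. Let $m^\pm$ be the corresponding flows from $m_0$. As in (7),
$$u^\pm_z=\mp\varepsilon\phi_t'+O(\varepsilon^2\sqrt T),\qquad|u^\pm_{zz}|\le C\varepsilon.\tag{30}$$
Also $\kappa(m^\pm_t)\le C\varepsilon$ and $\lambda(T)=5/2$. So (22) gives
$$\pm\langle\phi,m^\pm_T\rangle=\varepsilon\int_0^T\lambda+O(\varepsilon^2T)\ge\varepsilon T>\varepsilon^4 .$$
Thus $G(\cdot,m^\pm_T)$ equals $\mp\varepsilon\phi$ plus a constant. Both flows therefore solve (2), and they are distinct.

**The minimizer.** Put
$$J^\pm=\langle u^\pm(0,\cdot),m_0\rangle=\mp\varepsilon\bar Y-\int_0^T\langle P_tH(u^\pm_z(t,\cdot)),m_0\rangle\,dt .$$
By the verification argument, every controlled flow satisfies
$$\int_0^T\langle L(\alpha_t),m_t\rangle\,dt\mp\varepsilon\langle\phi,m_T\rangle\ge J^\pm ,$$
with equality only for the feedback $-H'(u_z^\pm)$ and the flow $m^\pm$.

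For $|y|\ge\varepsilon^4$ we have $\Gamma(y)=|y|-\Gamma_0$, with a constant $\Gamma_0\in[0,\varepsilon^4]$. So among flows with $\pm\langle\phi,m_T\rangle\ge\varepsilon^4$, the least potential is $J^\pm+\varepsilon\Gamma_0$, attained only at $m^\pm$. Flows with $|\langle\phi,m_T\rangle|<\varepsilon^4$ have potential at least $-\varepsilon^5$.

Since $H\ge0$ and $\varepsilon\le T\le T_1$, (29) gives
$$J^-+\varepsilon\Gamma_0\le\varepsilon\bar Y+\varepsilon^5<-\varepsilon^5 .$$
Since $H$ is even, (30) gives $H(u^+_z)-H(u^-_z)=O(\varepsilon^3\sqrt T)$. Hence
$$J^+-J^-=-2\varepsilon\bar Y+O(\varepsilon^3T^{3/2})\ge\varepsilon^3T\big(\tfrac18-C\sqrt T\big)>0 .$$
This proves (a).

**The selected sign.** In all three games $a=\lambda>0$, so $\beta=b(T)/3$. The expansion
$$(\phi')^2=\tfrac52+2\cos z-\tfrac12\cos2z-2\cos3z-2\cos4z$$
gives $\langle(\phi')^2\phi\rangle=3/4$. Therefore
$$\beta=-\tfrac14\ \text{ in (b)},\qquad\beta=\tfrac7{12}\ \text{ in (c)},\qquad\beta=0\ \text{ in (d)}.$$

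Apply Proposition 4 with $t_0=0$. With probability tending to one, $\mu^N_0$ satisfies (29). In that case
$$\ell(\mathbf X_0)\le C\varepsilon^2T^{3/2}<\varepsilon^2T/16 .$$
Thus $s_0\to\iota$ in probability, where $\iota=+1$ in (b) and $\iota=-1$ in (c) and (d). Since $s_t$ is a martingale with values in $[-1,1]$,
$$\mathbb E|s_t-\iota|=1-\iota\,\mathbb Es_0\to0,\qquad\text{uniformly in }t.\tag{31}$$

**Convergence of the flow.** We claim that
$$\frac1N\sum_i\mathbb E\int_0^T\big|p_i(t,\mathbf X_t)-u^\iota_z(t,X^i_t)\big|\,dt\to0.\tag{32}$$

In closed loop, let $d_N=\sup_t\mathbb E\|w_z(t,\cdot,\mathbf X_t)-u^\iota_z(t,\cdot)\|_\infty$. Compare (10) with the Duhamel formula for $u^\iota$. By (3), (7) and (31), $d_N\le o(1)+C\varepsilon d_N$, so $d_N\to0$. The bound on $q$ in (8) then gives (32).

In open loop, $f_i=p_i-u^\iota_z(t,x_i)$ satisfies $\mathcal Lf_i=u^\iota_{zz}(t,x_i)f_i$. By (31), $\mathbb E|f_i(T,\mathbf X_T)|\to0$ uniformly in $i$. Gronwall's lemma gives (32).

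Finally, let $\bar X^i$ start from $X^i_0$, with the same Brownian motion and with the Lipschitz drift $-H'(u^\iota_z)$. By (32) and Gronwall's lemma,
$$\frac1N\sum_i\mathbb E\sup_t|X^i_t-\bar X^i_t|\to0 .$$
The $\bar X^i$ are conditionally independent given $\mathbf X_0$, so their empirical flow converges to $m^\iota$. Hence $\mu^N\to m^\iota$ in probability in $C([0,T];\mathcal P)$. This proves (b), (c) and (d). $\square$
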